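\documentclass[12pt]{amsart}
\usepackage{amssymb}

\renewcommand{\:}{\colon}
\newcommand{\rarrow}{\longrightarrow}
\newcommand{\ot}{\otimes}
\renewcommand{\d}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\oL}{{\overline L}}
\newcommand{\ok}{{\overline k}}
\newcommand{\boZ}{{\mathbb Z}}
\newcommand{\boQ}{{\mathbb Q}}
\newcommand{\ga}{{\mathfrak a}}
\newcommand{\gh}{{\mathfrak h}}
\newcommand{\gm}{{\mathfrak m}}

\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ad}{ad}

\theoremstyle{plain}
\newtheorem*{thm}{Theorem}
\newtheorem*{lem}{Lemma}
\newtheorem*{lem1}{Lemma 1}
\newtheorem*{lem2}{Lemma 2}
\newtheorem*{prop}{Proposition}
\newtheorem*{cor}{Corollary}
\theoremstyle{definition}
\newtheorem*{rem}{Remark}
\newtheorem*{ex}{Example}
\newtheorem*{qst}{Question}

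\newcommand{\Section}[1]{\bigskip\section{#1}\medskip}

\begin{document}

\title{Curvature, two kinds of completions, \\
and radicals of homotopy Lie algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\tableofcontents

\section*{Introduction}
\medskip

\subsection{{}}
 Homotopy Lie algebras tend to be either very small or very far from
commutative.
 Let $R$ be a commutative Noetherian local ring with residue field~$k$.
 The Yoneda algebra $\Ext_R(k,k)$ is the enveloping algebra of a graded
Lie algebra $\pi^*(R)$.
 This Lie algebra lives in degrees $1$ and~$2$ when $R$ is a complete
intersection, and grows exponentially otherwise~\cite{Av}.
 Its \emph{radical}, the sum of all solvable ideals, is always
finite-dimensional~\cite{FHJLT}.

 There is a simple way to make the radical nonzero.
 If $R$ is the quotient of another local ring by a nonzero-divisor
lying in the square of the maximal ideal, then $\pi^*(R)$ has a central
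element of degree~$2$.
 Nothing similar has been observed in higher degrees.
 Jacobsson~\cite{Ja} conjectured that the center of $\pi^*(R)$ is
concentrated in degrees $1$ and~$2$, and Avramov and Halperin~\cite{AH}
asked whether this is true of the whole radical.

 There is a parallel problem in topology.
 Let $X$ be a simply connected finite complex of dimension~$N$.
 Its rational Gottlieb groups $G_q(X)\ot\boQ$ lie in the center of
the Lie algebra $\pi_*(\Omega X)\ot\boQ$.
 F\'elix and Halperin~\cite{FH} proved that their total dimension is
finite, and raised the question whether they vanish for $q\ge2N$.

\subsection{{}}  \label{intro-results}
 We solve both problems in the \emph{coformal} case, that is, when
the Lie algebra determines the ring or the rational homotopy type.

 On the algebraic side this means Koszul algebras.
 We show that \emph{for every commutative Koszul algebra $R$ over
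a field of characteristic different from\/~$2$, the radical of
$\pi^*(R)$ is concentrated in degrees $1$ and\/~$2$}.
 Moreover, the radical is entirely accounted for by polynomial
variables and a regular sequence of quadrics
(Theorem~\ref{koszul-algebras}).
 As an application, in characteristic zero the Hochschild cohomology
of a finite-dimensional commutative Koszul algebra is, modulo
nilpotents, a polynomial ring on generators of degree~$2$
(Theorem~\ref{yoneda-center}).

 On the topological side, we show that \emph{for every coformal
simply connected complex $X$ of dimension~$N$ with finitely many cells,
the radical of $\pi_*(\Omega X)\ot\boQ$ is concentrated in degrees at
most $2N-2$}, so that $G_q(X)\ot\boQ=0$ for $q\ge2N$
(Theorem~\ref{coformal-spaces}).
 Both bounds are attained.

 We do not settle the problems for arbitrary local rings and finite
complexes, and we prove nothing in characteristic~$2$.
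 The obstacles are explained in~\ref{questions}.

\subsection{{}}
 Our approach has parallels in Positselski's memoir~\cite{Pos}, where these
problems are not considered.
 Two of its themes are relevant.
 The first is that Koszul duality turns a central element $z$ of a Lie
algebra $L$ into a \emph{curvature}, which is a $2$-cocycle~$y$ in
the cochain algebra $C$ of $L/kz$ \cite[Example~6.6]{Pos}.
 The second is the distinction on which the derived categories of
the second kind are founded: an unbounded filtered complex has to be
told apart from its completion, as these are totalizations of
the same object by direct sums and by
products~\cite[0.1, 0.2, and~0.5]{Pos}.

 We proceed by inverting the curvature.
 The algebra $C$ is finite-dimensional in each bidegree, so
its Hochschild--Serre spectral sequences converge.
 For $C[y^{-1}]$ they only compute the cohomology of a completion,
which may well vanish when that of $C[y^{-1}]$ does not.
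 After restricting to a sufficiently deep ideal, the class~$y$ acquires
a square root.
 By a version of Hensel's lemma, the square root lifts to
the completion.
 We then show that, for the Lie algebras in question, completing
makes no difference.
 So $y$ has a square root in the cohomology of $C[y^{-1}]$ itself.
 When $z$ has a high degree, there is no room for such a class.

\subsection{{}}
 The closest earlier results known to us are the following.
 The theorems of~\cite{FH,FHJLT} bound the dimension of the Gottlieb
groups and of the radical, but not the degrees in which they live.
 For elliptic spaces, the bound $2N-1$ holds for all the rational
homotopy groups~\cite{FrH}.
 For rings, the answer is known when $\pi^*(R)$ can be described
explicitly, e.~g., for complete intersections and Golod rings.
 No such description is available for Koszul algebras, whose homological
behavior can be quite wild~\cite{Roos}.
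 The relation between central elements of degree~$2$ and deformations
was studied by L\"ofwall~\cite{Lof}, and we claim no novelty for that
part of Theorem~\ref{koszul-algebras}.
 Centers of ordinary Koszul Lie algebras were studied by
Blumer~\cite{Bl}.

 The lifting argument was suggested to us by Mathew's construction of
residue fields for Noetherian rational $E_\infty$-rings~\cite{Mat}.
 We do not use his theorem; our argument is elementary and works in
odd characteristic as well.

\subsection{{}}
 In Section~1 we fix the conventions and discuss odd elements with zero
square.
 The square root of the curvature is constructed in Section~2.
 In Section~3 we prove the two main theorems, which concern abstract
graded Lie superalgebras.
 The results stated in~\ref{intro-results} are deduced from them in
Section~4.

\Section{Graded Lie Superalgebras and Their Cochains}

\subsection{The cochain algebra}  \label{cochains}
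 Throughout the paper, $k$ is a field of characteristic different
from~$2$, and $\ok$ is its algebraic closure.
 A \emph{graded Lie superalgebra} is a Lie superalgebra
$L=\bigoplus_{w\ge1}L_w$ over~$k$ with $[L_i,L_j]\subset L_{i+j}$,
where the $L_w$ are finite-dimensional $\boZ/2$-graded vector spaces.
 The index~$w$ is called the \emph{weight}; it plays no role in the sign
rule.
 In characteristic~$3$ we include the axiom $[v,[v,v]]=0$.
 Subalgebras and ideals are presumed to be homogeneous for the weight
and the parity.
 We write $L_{\ge s}=\bigoplus_{w\ge s}L_w$ and denote by $\rad L$
the sum of all solvable ideals.

 Let $V_w$ be the dual space to $L_w$ with the parity reversed.
 The \emph{cochain algebra} $C(L)$ is the free supercommutative algebra
on $\bigoplus_wV_w$, endowed with the odd derivation~$d$ dual to
the bracket.
 So it is the tensor product of a polynomial algebra on the even
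generators and an exterior algebra on the odd ones.
 It is bigraded by the cohomological degree~$p$ and the weight~$w$.
 The space $V_w$ has bidegree $(1,w)$ and the differential has
bidegree~$(1,0)$.
 We denote the cohomology by $H(L)=\bigoplus H^p(L)_w$.

 We will use two standard facts (see, e.~g., \cite{May}).
 One has $H(L)\simeq\Ext_{U(L)}(k,k)$, and the enveloping algebra $U(L)$
is a free module over $U(\gh)$ for any subalgebra $\gh\subset L$.

 The difference $w-p$ is called the \emph{defect}.
 It is nonnegative on $C(L)$, and the differential lowers it by~$1$.

\subsection{Anisotropy}  \label{anisotropy}
 We call $L$ \emph{anisotropic} if $[v,v]\ne0$ for every~$w$ and every
nonzero odd element $v\in L_w\ot_k\ok$.

\begin{lem}
 Assume that $H^p(L_{\ge s})=0$ for all $p>r$.
 Then \par
\textup{(a)} the Lie superalgebra $L_{\ge s}$ is anisotropic; \par
\textup{(b)} if $m\ge s$ and $L$ has no nonzero central elements of
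weight\/ $\ge m$, then\/ $\rad L$ is concentrated in the weights\/~$<m$.
\end{lem}

\begin{proof}
 The assumption is preserved by field extensions.
 It says that the minimal free resolution of $k$ over the connected
graded algebra $U(L_{\ge s})$ has length at most~$r$.
 This resolution remains free over $U(\gh)$ for any subalgebra
$\gh\subset L_{\ge s}$, so $H^p(\gh)=0$ for $p>r$.
 An odd element $v$ with $[v,v]=0$ spans a subalgebra whose cohomology
is a polynomial ring in one variable.
 This proves~(a).

 For~(b), let $J$ be a solvable ideal with $J_{\ge m}\ne0$.
 The last nonzero term $\ga$ of the derived series of $J_{\ge m}$ is
an abelian ideal of~$L$.
 It is purely even by~(a).
 Its dimension is at most~$r$, since an even abelian Lie algebra of
dimension $r+1$ has $H^{r+1}\ne0$.
 The component of the highest weight in $\ga$ is then central in $L$,
contrary to the assumption.
\end{proof}

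\subsection{Koszul Lie superalgebras}  \label{koszul-lie}
 A graded Lie superalgebra $L$ is called \emph{Koszul} if $H^p(L)_w=0$
for $p\ne w$, i.~e., if $U(L)$ is a Koszul algebra~\cite{PP}.
 In this case $H(L)=\Sym(V_1)/(dV_2)$.

\begin{lem}
 If $L$ is Koszul, then $H^p(L_{\ge2})=0$ for all $p$ large enough.
 In particular, $L_{\ge2}$ is anisotropic.
\end{lem}

\begin{proof}
 Set $P=\Sym(V_1)$ and $A=H(L)$.
 Graded by the defect, the complex $C(L)$ is a resolution of $A$ by
free $P$-modules, and $C(L_{\ge2})=k\ot_PC(L)$.
 Hence $H^p(L_{\ge2})_w=\Tor^P_{w-p}(k,A)_w$.
 We have to show that $w-i$ is bounded on the support of
$\Tor_i^P(k,A)_w$.

 Write $P=P_0\ot\Lambda$, where $P_0$ is a polynomial algebra and
$\Lambda$ is an exterior algebra.
 The module $A$ has a finite filtration whose quotients $M$ are finitely
generated graded $P_0$-modules with the trivial action of~$\Lambda$.
 For these one has $\Tor^P(k,M)=\Tor^{P_0}(k,M)\ot\Tor^\Lambda(k,k)$.
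 The first factor is finite-dimensional, and the second one is
concentrated in the bidegrees with $w=i$.
 The last assertion follows from Lemma~\ref{anisotropy}(a).
\end{proof}

\Section{Square Roots of the Curvature}

\subsection{The curvature of a central element}  \label{curvature}
 In this section, $z\in L_m$ is a nonzero even central element.
 Set $\oL=L/kz$ and $C=C(\oL)$.
 Choose an odd generator $x\in V_m$ with $x(z)=1$.
 Centrality of $z$ means that
$$
 C(L)=C\oplus Cx, \qquad dx=y\in C.
$$
 Here $y$ is an even cocycle of bidegree $(2,m)$, which we call
the \emph{curvature}.
 The short exact sequence $0\rarrow C\rarrow C(L)\rarrow Cx\rarrow0$
yields the Gysin sequence
\begin{multline*}
 \dotsb\rarrow H^{p-2}(C)_{w-m}\overset{y}{\rarrow}H^p(C)_w
 \rarrow H^p(L)_w \\ \rarrow H^{p-1}(C)_{w-m}\overset{y}{\rarrow}
 H^{p+1}(C)_w\rarrow\dotsb
\end{multline*}

\begin{lem}
 Assume that $L$ is Koszul and $m\ge2$.
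 Then $y$ is a nonzero-divisor in $H(C)$ and $H(C)/yH(C)\simeq H(L)$.
 Consequently, $H(C)$ is spanned by elements of defect $(m-2)b$ and
weight at least $mb$, where $b\ge0$.
 If $m=2$, then $\oL$ is Koszul.
\end{lem}

\begin{proof}
 The map $H^p(L)_w\rarrow H^{p-1}(C)_{w-m}$ can only be nonzero for
$w=p$.
 But then its target has defect $1-m<0$ and vanishes.
 This proves the first assertion.
 By induction on the weight, $H(C)$ is spanned by products of the powers
$y^b$ with classes of defect zero; and $y$ has defect $m-2$.
\end{proof}

\subsection{Two completions}  \label{two-completions}
 Below, by a \emph{periodic algebra} we mean a $\boZ^2$-graded
supercommutative algebra $D$ with an odd differential of bidegree
$(1,0)$ and a chosen invertible even cocycle~$y$ of bidegree $(2,m)$.
 The zero algebra is allowed.
 Our examples are $C[y^{-1}]$ and its quotients by homogeneous
differential ideals.
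 Notice that $H(C[y^{-1}])=H(C)[y^{-1}]$.

 We say that $D$ \emph{has a root} if there is an even class
$\tau\in H(D)$ of bidegree $(1,m/2)$ such that $\tau^2=y$.
 When $m$ is odd, the component of this bidegree is zero, so
the condition means that $H(D)=0$.
 In any case, $\tau$ is invertible in the ring $H(D)$.

 Suppose that $u$ is an even generator of $C$ which is a cocycle.
 The $u$-adic filtration of $C$ is finite in every bidegree.
 This is no longer true for $D=C[y^{-1}]$, and one has to distinguish
between $D$ and its completion $\varprojlim D/u^nD$.

\begin{ex}
 Let $L$ be spanned by two odd elements of weights $1$ and~$5$ together
with their bracket~$z$, all other brackets of basis elements being zero.
 Then $C=k[u,v]$ has zero differential, and we can take $y=uv$.
 The completion of $D=k[u^{\pm1},v^{\pm1}]$ vanishes, so all
the quotients $D/u^nD$ have roots.
 But $D$ has none, as it contains no monomial of bidegree $(1,3)$.
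 This is the same phenomenon that makes the module $k[x,x^{-1}]$
distinguish the two kinds of derived categories in~\cite[0.5]{Pos}.
\end{ex}

\subsection{Lifting of roots}  \label{lifting}
 The first of the next two lemmas lifts a root to every finite stage
of the completion.
 The second one gives a condition under which it can be brought back
to the uncompleted algebra.

\begin{lem1}
 Let $D$ be a periodic algebra and $I\subset D$ be a nilpotent
homogeneous differential ideal.
 If $D/I$ has a root, then so does~$D$.
\end{lem1}

\begin{proof}
 Filtering by the powers of $I$, we can assume that $I^2=0$.
 Then $H(I)$ is a module over $H(D/I)$, and the connecting homomorphism
$\d\:H(D/I)\rarrow H(I)$ is an odd derivation.
 One has $\d(y)=0$, as $y$ is a cocycle in~$D$.
 For a root $\tau\in H(D/I)$ we get $2\tau\,\d(\tau)=\d(y)=0$.
 Since $2\tau$ is invertible, $\d(\tau)=0$.

 So $\tau$ lifts to an even class $\sigma\in H(D)$ of the same bidegree.
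 The class $\eps=\sigma^2-y$ lies in the image of $H(I)$, whence
$\eps^2=0$.
 Now $\sigma(1-\eps/2y)$ is a root, because
$(y+\eps)(1-\eps/y)=y$.
\end{proof}

\begin{lem2}
 Let $D$ be a periodic algebra and $u\in D$ be a homogeneous even
cocycle which is a nonzero-divisor in~$D$.
 Assume that the class of $u$ is nilpotent in $H(D)$.
 If $D/uD$ has a root, then so does~$D$.
\end{lem2}

\begin{proof}
 Choose $n$ such that $u^n=0$ in $H(D)$.
 By Lemma~1, there is a root $\tau\in H(D/u^{2n}D)$.
 Let $\tau'$ be its image in $H(D/u^nD)$.
 Consider the two short exact sequences
$$
 0\rarrow D\overset{u^{2n}}{\rarrow}D\rarrow D/u^{2n}D\rarrow0,
 \qquad
 0\rarrow D\overset{u^n}{\rarrow}D\rarrow D/u^nD\rarrow0.
$$
 The first one maps to the second one by $u^n$ on the left terms and by
the identity on the middle terms.
 Hence the connecting homomorphisms satisfy
$\d(\tau')=u^n\d(\tau)=0$, and $\tau'$ comes from a class
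$\sigma\in H(D)$.
 The ring homomorphism $H(D)\rarrow H(D/u^nD)$ is injective, its kernel
being $u^nH(D)=0$.
 Thus $\sigma^2=y$.
\end{proof}

\subsection{Existence of roots}  \label{existence}
 The algebra $C(\oL_{\ge s})$ is the quotient of $C$ by the generators
of weight~$<s$.
 We keep the notation $y$ for the image of the curvature in it.

\begin{prop}
 Assume that $k$ is algebraically closed, $m\ge2s-1$, and $L_{\ge s}$ is
anisotropic.
 Then the periodic algebra $C(\oL_{\ge s})[y^{-1}]$ has a root.
\end{prop}

\begin{proof}
 For $s\le i\le m/2$, the generators of weight $i$ are cocycles in
$C(\oL_{\ge i})$, and the differentials of the generators of weight~$2i$
are quadratic expressions in them.
 Let $\Gamma_i$ be the quotient of $\Sym(V_i)$ by these quadratic
expressions.
 There is an algebra homomorphism
$$
 \Gamma_i\rarrow H(\oL_{\ge i}).
$$
 By a \emph{point} of a superalgebra we mean a parity-preserving
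homomorphism to~$k$.
 The points of $\Gamma_i$ are the odd elements $v\in\oL_i=L_i$ such
that $[v,v]=0$ in~$\oL$.
 Since the ideal generated by finitely many odd elements is nilpotent,
Hilbert's Nullstellensatz applies to $\Gamma_i$ and its localizations
and quotients.

 Set $j=\lceil m/2\rceil\ge s$.
 Let us first show that $C(\oL_{\ge j})[y^{-1}]$ has a root.
 If $m$ is odd, every monomial in $y$ has a factor of weight~$<j$.
 So $y=0$ in $C(\oL_{\ge j})$, and the localization vanishes.

 Suppose that $m=2j$.
 Then the image of $y$ is a quadratic expression in $V_j$, and can be
viewed as an element of $\Gamma=\Gamma_j$.
 The points of $\Gamma/y\Gamma$ are the odd elements $v\in L_j$ with
$[v,v]=0$ in~$L$.
 By anisotropy, the only such point is $v=0$.
 Hence $\Gamma/y\Gamma$ is finite-dimensional and $\Gamma$ is a finitely
generated $k[y]$-module.
 In particular, $\Gamma$ has only finitely many points with $y=1$, and
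they are all nonzero.
 Choose an even element $t\in V_j$ that vanishes at none of them.
 Any point with $y\ne0$ is proportional to one with $y=1$, so
the algebra $(\Gamma/t\Gamma)[y^{-1}]$ has no points and is zero.
 Thus $t$ is invertible in $\Gamma[y^{-1}]$.

 The even elements of bidegree $(0,0)$ in $\Gamma[y^{-1}]$ form
a finite-dimensional commutative algebra.
 Every unit in such an algebra is a square, as $k$ is algebraically
closed of characteristic different from~$2$.
 Write $t^2/y=b^2$.
 The image of $t/b$ in $H(\oL_{\ge j})[y^{-1}]$ is the desired root.

 It remains to descend from $j$ to~$s$.
 List a homogeneous basis $u_1$,~\dots,~$u_n$ of the generators of
weights $s$,~\dots,~$j-1$ in the order of nondecreasing weight, and set
$$
 D_l=C(\oL_{\ge s})[y^{-1}]/(u_1,\dots,u_l), \qquad 0\le l\le n.
$$
 Then $u_l$ is a cocycle in $D_{l-1}$, and we know that $D_n$ has
a root.
 Suppose that $D_l$ has a root.
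 If $u_l$ is odd, it generates an ideal with zero square in $D_{l-1}$,
and Lemma~\ref{lifting}.1 provides a root for $D_{l-1}$.

 If $u_l$ is even, it is a polynomial variable before the localization,
hence a nonzero-divisor in $D_{l-1}$.
 Let $i$ be its weight.
 Since $2i<m$, one has $\oL_{2i}=L_{2i}$, and by anisotropy $0$ is
the only point of~$\Gamma_i$.
 So $u_l$ is nilpotent in $\Gamma_i$, and therefore in $H(\oL_{\ge i})$
and in $H(D_{l-1})$.
 Now Lemma~\ref{lifting}.2 provides a root for $D_{l-1}$.
 By induction, $D_0$ has a root.
\end{proof}

\Section{Centers and Radicals}

\subsection{Anisotropic case}  \label{anisotropic-case}
 The next Theorem says that a central element always leaves a trace in
the cohomology, in a weight at least half its own.

\begin{thm}
 Let $L$ be an anisotropic graded Lie superalgebra having a nonzero
central element of weight~$m$.
 Then $H^p(L)_w\ne0$ for some odd $p\ge1$ and some
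$w\in\{pm/2,\ (p+1)m/2\}$.
\end{thm}

\begin{proof}
 We can assume that $k$ is algebraically closed.
 The center is purely even by anisotropy, so the constructions of
Section~2 apply.

 Suppose that $y$ is nilpotent in $H(C)$, and let $n\ge1$ be minimal
with $y^n=0$.
 By the Gysin sequence, the nonzero class $y^{n-1}$ is the image of
a class in $H^{2n-1}(L)_{nm}$.
 This is the second alternative, with $p=2n-1$.

 Otherwise $H(C)[y^{-1}]\ne0$.
 By Proposition~\ref{existence} with $s=1$, this ring contains
an invertible element of bidegree $(1,m/2)$.
 Hence $H^p(C)_{pm/2}\ne0$ for some odd~$p$.
 Take the minimal such~$p$.
 Then $H^{p-2}(C)_{(p-2)m/2}=0$, and by the Gysin sequence
$H^p(C)_{pm/2}$ embeds into $H^p(L)_{pm/2}$.
\end{proof}

\begin{rem}
 Anisotropy cannot be dropped.
 In Example~\ref{two-completions} one has $m=6$ and
$H(L)=k[u,v]/(uv)$, so the cohomology lives in the bidegrees $(p,p)$
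and $(p,5p)$.
\end{rem}

\subsection{Koszul case}  \label{koszul-case}
 A Koszul Lie superalgebra can have odd elements of weight~$1$ with zero
square, so Lemma~\ref{lifting}.2 does not suffice for it.
 We will compare $C[y^{-1}]$ with its completion by counting degrees
instead.

\begin{thm}
 Let $L$ be a Koszul graded Lie superalgebra over a field of
characteristic different from\/~$2$.
 Then\/ $\rad L$ is concentrated in the weights $1$ and\/~$2$.
 Its component of weight\/~$2$ is even and central.
\end{thm}

\begin{proof}
 By Lemmas~\ref{koszul-lie} and~\ref{anisotropy}, the center of $L$ is
even in the weights~$\ge2$, and it suffices to show that it vanishes in
the weights~$\ge3$.
 Indeed, then $\rad L$ vanishes in these weights, and its component of
weight~$2$ is central for weight reasons.
 We can assume that $k$ is algebraically closed.

 Let $z$ be a nonzero even central element of weight $m\ge3$, and set
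$D=C[y^{-1}]$.
 By Lemma~\ref{curvature}, one has $y\ne0$ in $H(D)$, and $H(D)$ is
spanned by elements of defect $(m-2)b$ and weight at least $mb$, where
now $b\in\boZ$.
 The defect of the bidegree $(1,m/2)$ equals $(m-2)/2$, which is not
a multiple of $m-2$.
 Therefore,
\begin{equation}  \label{no-room}
 H^1(D)_{m/2}=0, \qquad 0\ne y\in H^2(D)_m.
\end{equation}

 Let $u_1$,~\dots,~$u_e$ be a basis of the even generators of
weight~$1$, and set $D^{(n)}=D/(u_1^n,\dots,u_e^n)$.
 All the generators of weight~$1$ are cocycles, and they generate
a nilpotent ideal in $D^{(n)}$.
 The quotient by this ideal is $C(\oL_{\ge2})[y^{-1}]$, which has a root
by Proposition~\ref{existence} with $s=2$.
 By Lemma~\ref{lifting}.1, the algebra $D^{(n)}$ has a root for
every~$n\ge1$.

 The elements $u_1^n$,~\dots,~$u_e^n$ form a regular sequence on~$D$.
 So $D^{(n)}$ is quasi-isomorphic to the Koszul complex
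$$
 K=D\ot\Lambda(\eps_1,\dots,\eps_e), \qquad d\eps_i=u_i^n,
$$
where the $\eps_i$ have weight~$n$ and defect~$1$.
 The complex $K/D$ has a finite filtration whose quotients are
the complexes $D\,\eps_{i_1}\dotsm\eps_{i_r}$ with $1\le r\le e$.
 The cohomology of such a complex is spanned by elements of defect
$(m-2)b+r$ and weight at least $mb+nr$.
 If this defect is nonnegative, then $b\ge-e$, and the weight is at
least $n-me$.

 Take $n>m(e+1)$.
 Then $K/D$ has no cohomology in the bidegrees of nonnegative defect
and weight~$\le m$.
 Hence the map $H(D)\rarrow H(D^{(n)})$ is an isomorphism in all such
bidegrees, including $(1,m/2)$ and $(2,m)$.
 So \eqref{no-room} holds for $D^{(n)}$ as well.
 This contradicts the existence of a root for $D^{(n)}$.
\end{proof}

\begin{cor}
 If $L$ is a Koszul graded Lie algebra without odd part, then its radical
coincides with its center and is concentrated in weight\/~$1$.
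\end{cor}

\begin{proof}
 In this case all the generators of $C$ are odd.
 The curvature of a central element involves finitely many of them, so
it is nilpotent.
 By Lemma~\ref{curvature}, there are no nonzero central elements of
weight~$2$.
 Thus $\rad L\subset L_1$, and an ideal contained in $L_1$ is central.
\end{proof}

\Section{Koszul Algebras and Coformal Spaces}

\subsection{Koszul algebras}  \label{koszul-algebras}
 Let $R$ be a commutative Koszul algebra, generated over $R_0=k$ by
a finite-dimensional space~$R_1$.
 View $L=\pi^*(R)$ as a graded Lie superalgebra with $L_w=\pi^w(R)$ of
parity $w\bmod2$.
 The algebra $U(L)=\Ext_R(k,k)$ is the quadratic dual of~$R$.
 By Koszul duality, $L$ is Koszul and $H(L)\simeq R$.
 Conversely, if $L$ is a Koszul Lie superalgebra with purely odd $L_1$,
then $H(L)$ is a commutative Koszul algebra with the homotopy Lie
algebra~$L$ (see~\cite{Av,PP}).

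 A Noetherian local ring $(R,\gm,k)$ is called \emph{Koszul} if
the graded algebra $\gr_\gm R$ is.
 Recall that $k$ has characteristic different from~$2$.

\begin{thm}
\textup{(a)} Let $R$ be a commutative Koszul algebra or a Koszul local
ring.
 Then the radical of $\pi^*(R)$ is concentrated in degrees $1$
and\/~$2$, and its component of degree\/~$2$ is central. \par
\textup{(b)} Let $R$ be a commutative Koszul algebra, and let $s$ and
$c$ be the dimensions of the two components of this radical.
 Then
$$
 R\simeq R'[u_1,\dots,u_s]/(f_1,\dots,f_c),
$$
where the $u_i$ are variables of degree\/~$1$, the $f_i$ form a regular
sequence of quadrics, and $R'$ is a Koszul algebra such that $\pi^*(R')$
has zero radical.
\end{thm}

\begin{proof}
 Part~(a): for algebras, this is Theorem~\ref{koszul-case}.
 For a Koszul local ring, the linear part of the minimal free resolution
of $k$ over $R$ is the minimal free resolution of $k$ over
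$\gr_\gm R$ \cite[Section~1]{HI}.
 The multiplication by $\Ext^1$ in the Yoneda algebra is read off from
the linear part.
 So the Yoneda algebras of $R$ and $\gr_\gm R$ are the same quotient of
the tensor algebra of $(\gm/\gm^2)^*$.
 By the Poincar\'e--Birkhoff--Witt theorem, both homotopy Lie algebras
coincide with the Lie subalgebra generated by the elements of
degree~$1$, and $\pi^*(R)\simeq\pi^*(\gr_\gm R)$.

 Part~(b): write $N=N_1\oplus N_2$ for the radical of $L=\pi^*(R)$.
 Applying Lemma~\ref{curvature} with $m=2$ successively to the elements
of a basis of $N_2$, we see that $L/N_2$ is Koszul and that $R$ is
the quotient of $H(L/N_2)$ by a regular sequence of $c$~quadrics.
 The image of $N_1$ is central in $L/N_2$.
 Hence $C(L/N_2)=C(L/N)[u_1,\dots,u_s]$, where the $u_i$ are even
cocycles of weight~$1$.
 It follows that $L/N$ is Koszul and $H(L/N_2)=R'[u_1,\dots,u_s]$ with
$R'=H(L/N)$.
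 Finally, $\pi^*(R')=L/N$ has zero radical, since $N$ is solvable.
\end{proof}

 The algebra $R=k[u]/(u^2)$ shows that degree~$2$ does occur.

\subsection{The center of the Yoneda algebra}  \label{yoneda-center}
 The proof below starts with a standard observation relating the center
of an enveloping algebra to finite-dimensional ideals
(cf.~\cite{BP}).

\begin{thm}
 Let $R$ be a finite-dimensional commutative Koszul algebra over a field
of characteristic zero, and let $Z$ be the space of central elements
in $\pi^2(R)$.
 Then \par
\textup{(a)} the graded center of\/ $\Ext_R(k,k)$ is the polynomial ring\/
$\Sym(Z)$; \par
\textup{(b)} the quotient of the Hochschild cohomology ring $HH^*(R)$ by
the ideal generated by its homogeneous nilpotent elements is isomorphic
to\/ $\Sym(Z)$.
\end{thm}

\begin{proof}
 Part~(a): set $L=\pi^*(R)$, so that $\rad L=N_1\oplus Z$ by
Theorem~\ref{koszul-algebras}.
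 Symmetrization identifies the graded center of $U(L)$ with
the $L$-invariants in $\Sym(L)$.
 Let $c\in\Sym^n(L)\subset L^{\ot n}$ be an invariant of a fixed weight,
where $n\ge1$.
 Let $W\subset L$ be the minimal subspace for which
$c\in W\ot L^{\ot n-1}$.
 It is finite-dimensional and homogeneous.
 By invariance, $(\ad v\ot1)(c)$ belongs to $W\ot L^{\ot n-1}$ for every
$v\in L$, so $W$ is an ideal.
 Being finite-dimensional and positively graded, it is nilpotent.
 By symmetry, we get
$$
 c\in\Sym(W)\subset\Sym(\rad L)=\Sym(Z)\ot\Lambda(N_1).
$$

 Choose a basis $\theta_1$,~\dots,~$\theta_s$ of $N_1$.
 The element $\theta_i$ acts on the latter algebra as the operator
$\sum_jB_{ij}\,\d/\d\theta_j$, where $B_{ij}=[\theta_i,\theta_j]\in Z$.
 The elements $v\in L_1\ot\ok$ with $[v,v]=0$ are the $\ok$-points
of~$R$, so there is only the zero one.
 Thus the quadratic forms $v\mapsto\lambda([v,v])$ on $N_1\ot\ok$, where
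$\lambda\in Z^*\ot\ok$, have no common nontrivial zero.
 By Bertini's theorem, a general one is nondegenerate; so $\det B\ne0$
in $\Sym(Z)$.
 It follows that $c$ is annihilated by all the $\d/\d\theta_j$, i.~e.,
$c\in\Sym(Z)$.
 The converse inclusion is clear.

 Part~(b): for a Koszul algebra, the image of the natural homomorphism
$HH^*(R)\rarrow\Ext_R(k,k)$ is the graded center~\cite{BGSS}.
 For a finite-dimensional local algebra with residue field~$k$, its
kernel is a nilpotent ideal~\cite[Section~4]{SS}.
 It remains to apply~(a).
\end{proof}

\subsection{Coformal spaces}  \label{coformal-spaces}
 For a simply connected space $X$ with finite-dimensional rational
cohomology, set $L_X=\pi_*(\Omega X)\ot\boQ$.
 This is a graded Lie superalgebra whose weight and parity are given by
the degree.
 The space $X$ is called \emph{coformal} if its minimal Sullivan model
is isomorphic to $C(L_X)$, the bidegree $(p,w)$ being placed in
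degree $p+w$ (see~\cite{FHT}).

 The \emph{Gottlieb group} $G_q(X)\subset\pi_q(X)$ is the image of
the $q$-th homotopy group of the space of self-equivalences of $X$ under
the evaluation map.
 Its elements have zero Whitehead products with all elements of
$\pi_*(X)$, so $G_q(X)\ot\boQ$ lies in the center of $L_X$, in
degree $q-1$.

\begin{thm}
 Let $X$ be a simply connected coformal space whose rational cohomology
is finite-dimensional and vanishes above a degree $N\ge2$.
 Then the radical of $L_X$ is concentrated in degrees\/ $\le2N-2$.
 In particular, $G_q(X)\ot\boQ=0$ for all $q\ge2N$.
\end{thm}

\begin{proof}
 One has $H^p(L_X)_w=0$ whenever $p+w>N$.
 So Lemma~\ref{anisotropy} applies with $s=1$, and $L_X$ is anisotropic.
 If $L_X$ has a nonzero central element of degree~$m$, then by
Theorem~\ref{anisotropic-case} one has $H^p(L_X)_w\ne0$ for some $p\ge1$
and $w\ge m/2$.
 Hence $1+m/2\le N$.
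 It remains to use Lemma~\ref{anisotropy}(b).
\end{proof}

 For the sphere $S^N$ with $N$ even, the Whitehead square of
the fundamental class is a rational Gottlieb element in degree $2N-1$.
 So the bound cannot be improved.
 In this example $C=\boQ[t]$ and $y=t^2$, and the root of the curvature
is the class $t$ detecting the top cell.

\subsection{Remaining cases}  \label{questions}
 The minimal model of an arbitrary local ring or finite complex has
a differential with terms of order higher than two.
 Centrality of $z$ only says that the dual generator $x$ is absent from
the quadratic terms.
 When $x$ occurs in higher terms, the remaining generators do not form
a differential subalgebra, and there is no complex $C$ in which
the curvature could be inverted.
 This is the point at which we use coformality.

 The assumption on the characteristic enters essentially through
Lemma~\ref{lifting}.1, since the equation $\tau^2=y$ is inseparable in
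characteristic~$2$.

\begin{qst}
 Can the homotopy Lie algebra of a Koszul algebra over a field of
characteristic~$2$ contain an element of odd degree~$\ge3$ whose
square is nonzero and central?
\end{qst}

\end{document}
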